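\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\qed}{$\;\;\;\Box$}
\newenvironment{proof}[1][Proof]{\par\smallbreak\noindent{\bf #1.~}}{\unskip\nobreak\hfill\qed\par\medbreak}
\newcounter{claim}
\newenvironment{claim}{\refstepcounter{claim}\par\medskip\noindent{\bf Claim~\theclaim.} }{\par\smallskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\U}{{\cal U}}
\newcommand{\limu}{\lim\nolimits_{\cal U}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\title{Weak Limits of Solutions to Semilinear Hyperbolic Systems\\ with Any Number of Equations}
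\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study systems of $N$ semilinear hyperbolic equations in one space dimension, with distinct constant speeds and arbitrary bounded sequences of initial data. The weak limits of the solutions are known for $N\le3$. We determine them for every $N$. Along a subsequence, each component is asymptotic in $L^2$ to a function of its own initial value and of countably many phases, which are one-parameter orbits on nilmanifolds of step at most $N-2$. These functions solve a closed system, and the step $N-2$ cannot be lowered. We also decide when the scalar resonant phases of geometric optics are enough. This happens if and only if $N\le3$, or $N=4$ and the cross-ratio of the speeds is transcendental.
\end{abstract}

\section{Introduction}

A bounded sequence of solutions to a nonlinear hyperbolic system need not converge strongly, and its weak limit need not solve the system. Oscillations in the data travel along characteristics and interact. When their phases are prescribed, the interaction is described by nonlinear geometric optics \cite{HMR,JMR93}. When the data are only bounded, one faces the problem of determining all weak limits of the solutions in terms of the data. This problem goes back to Tartar \cite{T} and to McLaughlin, Papanicolaou, and Tartar \cite{MPT}.

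For two semilinear equations in one space dimension, the Young measures of the data determine the limit. Joly, M\'etivier, and Rauch \cite{JMR95} extended this to three equations with nonresonant characteristic fields. M\'etivier and Schochet \cite{MS} settled the resonant case of three equations, which includes constant speeds. There the data have to be compared with linear phases. For four waves, Christ \cite{C} proved weak continuity of products under nonresonance and further generic hypotheses, which exclude constant speeds. As far as we know, no description of the limits has been available for four or more equations with constant speeds and a general nonlinearity. We give one for any number of equations.

In $\Pi=\R\times(0,T)$ we study the problem
\begin{eqnarray}
(\partial_t+\la_j\partial_x)u_j^\nu&=&F_j(x,t,u^\nu),\qquad 1\le j\le N,\label{eq:1}\\
u^\nu(x,0)&=&\vphi^\nu(x),\label{eq:2}
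\end{eqnarray}
where $N\ge3$, $\la_1<\dots<\la_N$ are constants, and $\nu\to\infty$. The data are real and measurable, with $|\vphi_j^\nu|\le M$. The function $F$ is bounded, measurable in $(x,t)$, and uniformly Lipschitz in $u$. After a truncation, this covers bounded sequences of solutions with locally Lipschitz nonlinearities. Put
$$
y_j=x-\la_jt,\qquad w_j^\nu(y,t)=u_j^\nu(y+\la_jt,t).
$$
A solution is understood as the unique bounded solution of
\begin{equation}\label{eq:int}
w_j^\nu(y,t)=\vphi_j^\nu(y)+\int_0^tF_j\Bigl(y+\la_j\tau,\tau,\bigl(w_i^\nu(y+(\la_j-\la_i)\tau,\tau)\bigr)_{i\le N}\Bigr)d\tau .
\end{equation}

\begin{defn}\rm
A {\it nilmanifold of step $\le s$} is a compact quotient $G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group of step $\le s$ and $\Gamma$ is a discrete subgroup. A {\it phase} is a sequence of maps $y\mapsto\exp(yA^\nu)\Gamma$, with arbitrary $A^\nu$ in the Lie algebra $\g$ of $G$. A {\it phase system} is a countable family of phases. We regard it as one sequence of maps $\theta^\nu:\R\to Y$ into the product $Y$ of the nilmanifolds.
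\end{defn}
For $s=1$ these are the linear phases $yA^\nu$ modulo $\Z^n$.

Our main result (Theorems~\ref{thm:main} and~\ref{thm:conv}) says that phases of step $\le N-2$ describe all limits. The phases are selected from the data and do not depend on $F$. They interact through Haar measures on subnilmanifolds, and the resulting profile system is uniquely solvable. Theorem~\ref{thm:poly} shows that the noncommutative phases are indispensable for all speeds if $N\ge5$, and for $N=4$ exactly when the cross-ratio of the speeds is algebraic.

Our argument has a parallel in the mechanism that Kmit \cite{K} used to prove eventual smoothness of solutions to linear initial-boundary problems. In the integral form of a strictly hyperbolic system, the $j$-th equation integrates all other components transversely to their characteristics. A change of variables then shows that the integral terms are more regular than the data, so that roughness survives only in the transported term. For a product of several components the gain of derivatives is lost. We show that a gain of structure remains: a transversal integral of arbitrary bounded waves is close in $L^2$ to a continuous function of one phase (Lemma~\ref{lem:comp}).

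The tools that identify this structure come from additive combinatorics. They are the norms of Gowers \cite{Go}, the inverse theorem of Green, Tao, and Ziegler \cite{GTZ}, and the equidistribution theorem of Green and Tao \cite{GT}. Lemmas~\ref{lem:vN}--\ref{lem:fact} adapt arguments from these papers to the real line. For a fixed dynamical system, the role of nilmanifolds in multiple averages was established in \cite{HK,Zi}, and the Heisenberg obstruction for four-term progressions appears in \cite{FW}. Algebraic cross-ratios also govern the number of similar copies of a finite pattern \cite{LR}. Our results are qualitative, and we do not treat variable speeds.

\section{Bounded initial data}\label{sec:main}

Given a phase system, set
$$
Z=\R\times Y\times[-M,M],\qquad z_j^\nu(y)=(y,\theta^\nu(y),\vphi_j^\nu(y)).
$$
Points of $Z$ are written $z=(y,\theta,a)$. Along a subsequence, the image of Lebesgue measure under
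$$
(x,t)\mapsto\bigl(x,t,z_1^\nu(y_1),\dots,z_N^\nu(y_N)\bigr),\qquad (x,t)\in\R^2,
$$
converges vaguely to a measure ${\bf P}$, and the image of Lebesgue measure under $z_j^\nu$ converges to
$$
\rho_j=dy\,\mu_y(d\theta)\,\sigma_j(y,\theta;da).
$$
The probability kernel $\sigma_j$ is the two-scale Young measure of the $j$-th datum. The image of ${\bf P}$ under $(z_j,t)$ is $\rho_j\otimes dt$. We write $E_j$ for the conditional expectation given $(z_j,t)$.

The image of ${\bf P}$ under $(x,t,\theta_1,\dots,\theta_N)$ has the form $dx\,dt\,m_{x,t}(d\theta_1\dots d\theta_N)$. The probability measures $m_{x,t}$ depend only on the phases and the speeds. Let $m^j_{x,t,\theta}$ be $m_{x,t}$ conditioned on $\theta_j=\theta$.

Let $\|\cdot\|$ denote the $L^2$ norm with weight $e^{-|y|}$, both for $dy\,dt$ on $\R\times[0,T]$ and for $\rho_j\otimes dt$ on $Z\times[0,T]$.

\begin{defn}\rm
A bounded sequence $w^\nu(y,t)$ has the {\it profile} $U\in L^\infty(\rho_j\otimes dt)$ if
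$$
\lim_{\nu\to\infty}\|w^\nu-V(z_j^\nu(y),t)\|=\|U-V\|
$$
for every bounded continuous $V$. The same term is used for functions independent of $t$.
\end{defn}
Since $\|V(z_j^\nu,t)\|\to\|V\|$, this is equivalent to the existence of bounded continuous $V_n\to U$ with $\lim_n\limsup_\nu\|w^\nu-V_n(z_j^\nu,t)\|=0$. Hence the property is preserved under sums, under multiplication by $V(z_j^\nu,t)$, and under limits in $\|\cdot\|$ that are uniform in $\nu$.

The {\it profile system} for the unknowns $U_j(z,t)$ is
\begin{equation}\label{eq:prof}
U_j(y,\theta,a,t)=a+\int_0^t\!\!\int F_j(x,\tau,U_1,\dots,U_N)\prod_{i\ne j}\sigma_i(y_i,\theta_i;da_i)\,dm^j_{x,\tau,\theta}\,d\tau .
\end{equation}
In the integrand, $x=y+\la_j\tau$, $y_i=x-\la_i\tau$, $U_i=U_i(y_i,\theta_i,a_i,\tau)$, and $(\theta_j,a_j)=(\theta,a)$.

For bounded compactly supported functions $f_i$ we define the {\it transversal integral} and the associated form by
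$$
D_j[f](y)=\int_\R\prod_{i\ne j}f_i\bigl(y+(\la_j-\la_i)t\bigr)dt,\qquad
\Lambda(f)=\iint\prod_{i=1}^Nf_i(y_i)\,dx\,dt=\int f_jD_j[f]\,dy .
$$
As $N\ge3$, the function $D_j[f]$ is bounded and compactly supported.

\begin{defn}\rm
A phase system is {\it closed for the data} $\vphi^\nu$ if the limits ${\bf P}$, $\rho_j$ exist and, for all $j$ and all $W_i\in C_c(Z)$, the sequence $D_j[(W_i(z_i^\nu))_{i\ne j}]$ has a profile independent of $a$. It is {\it closed} if it is closed for zero data.
\end{defn}

\begin{theorem}\label{thm:main}
For any bounded sequence of data there are a subsequence and a phase system of step $\le N-2$, both independent of $F$, such that the system is closed for these data. Whenever a phase system is closed for the data, the following hold.
\begin{enumerate}
\item[{\bf 1.}] Let $G/\Gamma$ be a finite product of factors of $Y^N$. There are a subnilmanifold $H\Gamma/\Gamma$ and a polynomial map $\eps:\R^2\to G$ such that, for almost every $(x,t)$, the projection of $m_{x,t}$ is the translate by $\eps(x,t)$ of the Haar probability measure of $H\Gamma/\Gamma$.
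\item[{\bf 2.}] ${\bf P}=dx\,dt\,m_{x,t}(d\theta_1\dots d\theta_N)\prod_j\sigma_j(y_j,\theta_j;da_j)$.
\item[{\bf 3.}] For every $F$, system (\ref{eq:prof}) has a unique bounded solution, and $w_j^\nu$ has the profile $U_j$. In particular, for every continuous $\Phi$,
\begin{equation}\label{eq:young}
\Phi(u^\nu)\stackrel{*}{\rightharpoonup}\int\Phi(U_1,\dots,U_N)\prod_j\sigma_j(y_j,\theta_j;da_j)\,dm_{x,t}\quad\mbox{in }L^\infty(\Pi).
\end{equation}
\end{enumerate}
\end{theorem}

A system that is closed for some data is closed. The next theorem shows that there is no other constraint, so that (\ref{eq:young}) lists exactly the possible limits.

\begin{theorem}\label{thm:conv}
Every phase system of step $\le N-2$ can be enlarged, along a subsequence, to a closed one of step $\le N-2$. For a closed system and arbitrary Borel probability kernels $\sigma_j$ on $[-M,M]$, there are data along a subsequence for which the system is closed and whose two-scale Young measures are the $\sigma_j$.
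\end{theorem}

The proofs need four lemmas. We write $e(s)=e^{2\pi is}$. A function is {\it admissible} if it is measurable, bounded by $1$, and supported in $I=[-R,R]$. Here $R$ is a fixed integer on which the constants may depend. With $\Delta_hf(y)=f(y+h)\overline{f(y)}$, the Gowers norms are defined by
$$
\|f\|_{U^1}=\Bigl|\int f\Bigr|,\qquad \|f\|_{U^{k+1}}^{2^{k+1}}=\int\|\Delta_hf\|_{U^k}^{2^k}\,dh .
$$

\begin{lemma}\label{lem:vN}
For admissible $f_i$ and all $j\ne k$,
$$
|\Lambda(f)|\le C\|f_j\|_{U^{N-1}},\qquad \|D_k[f]\|_{L^2}^2\le C\|f_j\|_{U^{N-1}}.
$$
\end{lemma}
\begin{proof}
We prove the first bound by induction on the number of factors. For two factors, transversality lets us take $y_1,y_2$ as variables of integration, and $\Lambda=c\int f_1\int f_2$. For $N$ factors, the Cauchy--Schwarz inequality gives
$$
|\Lambda(f)|^2\le|I|\int|D_k[f]|^2dy=|I|\int\Lambda'\bigl((\Delta_{(\la_k-\la_i)h}f_i)_{i\ne k}\bigr)dh,
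$$
where $\Lambda'$ is the form for the speeds $\la_i$, $i\ne k$. The variable $h$ ranges over a bounded set. By the induction hypothesis and H\"older's inequality, the right-hand side is at most
$C\int\|\Delta_hf_j\|_{U^{N-2}}dh\le C\|f_j\|^2_{U^{N-1}}$.
The second bound follows from the first with $f_k$ a multiple of $\overline{D_k[f]}$, on a larger interval.
\end{proof}

A {\it filtration} is a chain of subalgebras $\g=\g_0=\g_1\supset\g_2\supset\dots$, ending in $0$, with $[\g_i,\g_k]\subset\g_{i+k}$ and with each $\g_i$ rational with respect to $\Gamma$. Unless stated otherwise we use the lower central series. A map $g:\R^d\to G$ is {\it polynomial} if $\log g(z)=\sum_\alpha z^\alpha A_\alpha$ with $A_\alpha\in\g_{|\alpha|}$. By the Baker--Campbell--Hausdorff formula, such maps form a group. A {\it character} is a continuous homomorphism $\chi:G\to\R$. It is {\it integer} or {\it rational} if its values on $\Gamma$ are so.

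We use two published results.

\smallskip\noindent{\bf (A)} \cite[Theorem 1.3]{GTZ}, where the earlier cases $s\le2$ are also recalled. For $s\ge1$ and $\delta>0$ there are $c,L>0$ and finitely many nilmanifolds of step $\le s$ with the following property. If $f:\{1,\dots,n\}\to{\mathbb C}$ satisfies $|f|\le1$ and its normalized discrete $U^{s+1}$ norm is at least $\delta$, then
$$
\Bigl|\frac1n\sum_kf(k)\overline{W_0(g^kb\Gamma)}\Bigr|\ge c
$$
for one of these nilmanifolds $G/\Gamma$, some $g,b\in G$, and some $L$-Lipschitz $W_0$ with $|W_0|\le1$. Taking products, we may use a single nilmanifold.

\smallskip\noindent{\bf (B)} \cite[Theorem 2.9]{GT}. Given a nilmanifold with a filtration, a Lipschitz function $W$ on it, and $\delta>0$, there are $C$ and a finite set of nonzero integer characters with the following property. If $g:\R\to G$ is polynomial and $\frac1n\sum_{k=1}^nW(g(k)\Gamma)$ differs from the Haar integral of $W$ by more than $\delta$, then one of these characters satisfies $\chi(g(k))=\sum_l\alpha_l\binom kl$ with $n^l\,{\rm dist}(\alpha_l,\Z)\le C$ for all $l\ge1$.

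\begin{lemma}\label{lem:inv}
For $s\ge1$ and $\delta>0$ there are a nilmanifold $\tilde G/\tilde\Gamma$ of step $\le s$, a compact set ${\cal K}\subset C(\tilde G/\tilde\Gamma)$, and $c>0$ with the following property. If $f$ is admissible and $\|f\|_{U^{s+1}}\ge\delta$, then
$|\int f(y)\overline{W(\exp(yA)\tilde\Gamma)}\,dy|\ge c$
for some $W\in{\cal K}$ and $A\in\tilde\g$.
\end{lemma}
\begin{proof}
By approximation in $L^1$ we may assume that $f$ is continuous. The discrete norms of $k\mapsto f(k/n)$, $|k|\le Rn$, are given by Riemann sums. So (A) applies for large $n$, with a parameter depending only on $\delta$, $s$, and $R$. Fix a continuous $\psi$ supported in $(0,1)$ with $0\le\psi\le2$ and $\int\psi=1$. For large $n$ we obtain
$$
\Bigl|\int f(y)\overline{S(ny)}\,dy\Bigr|\ge c,\qquad S(u)=\sum_{k\in\Z}\psi(u-k)W_0(g^kb\Gamma).
$$
It remains to write $S$ as a function along a one-parameter orbit. We use the lifting of \cite[Appendix C]{GTZ}.

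Let $\p_i$ be the Lie algebra of polynomials $\sum_kv^kA_k$ with $A_k\in\g_{i+k}$, and let $P_i=\exp\p_i$. Then
$$
[\p_i,\p_l]\subset\p_{i+l},\qquad\partial_v\p_i\subset\p_{i+1},\qquad\p_{s+1}=0.
$$
Let $P_\Gamma=\{p\in P_0:p(\Z)\subset\Gamma\}$. Every $p\in P_i$ has a unique expansion $p(v)=p_0p_1^vp_2^{\binom v2}\cdots$ with $p_k\in\exp\g_{i+k}$, and $p\in P_\Gamma$ if and only if all $p_k\in\Gamma$ \cite[Appendix B]{GTZ}. Right multiplication by $\gamma^{\binom vk}$ keeps $p_0,\dots,p_{k-1}$ and turns $p_k$ into $p_k\gamma$. Reducing $p_0,p_1,\dots$ in turn, we see that $P_\Gamma\cap P_i$ is discrete and cocompact in $P_i$.

Form $P_0\rtimes\R$, where the element $\tau_u$ of $\R$ acts by $\tau_up\tau_u^{-1}=p(\cdot+u)$. The function
$$
\hat W(\tau_up)=\sum_k\psi(u-k)W_0(p(k)\Gamma)
$$
is continuous and right-invariant under $P_\Gamma\rtimes\Z$. Write the polynomial $g^vb$ as $q\gamma$, with $\gamma\in P_\Gamma$ and $q$ in a fixed compact subset of $P_0$. Then
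$$
S(u)=\hat W(\tau_uq)=\hat W(q\exp(uB)),\qquad B={\rm Ad}(q^{-1})\partial_v\in\partial_v+\p_1 .
$$
The group $\tilde G=P_1\rtimes\R$ has step $\le s$, contains $\exp(uB)$, and has the cocompact lattice $\tilde\Gamma=(P_\Gamma\cap P_1)\rtimes\Z$. The functions $W=\hat W(q\,\cdot)$ on $\tilde G/\tilde\Gamma$ range over a compact set, because $W_0$ and $q$ do. Take $A=nB$.
\end{proof}

Fix a free ultrafilter $\U$ on the set of indices $\nu$. A {\it wave} is a sequence $W(\theta^\nu(y))$, where $\theta^\nu$ is a phase of step $\le N-2$ and $W$ is continuous. Since we can take products of nilmanifolds, waves form an algebra.

\begin{lemma}\label{lem:comp}
Let $\delta>0$.
\begin{enumerate}
\item[{\bf 1.}] For admissible $f^\nu$ there is a wave $n^\nu$ with $|n^\nu|\le1$ such that $r^\nu=(f^\nu-n^\nu)1_I$ satisfies $\limu\|r^\nu\|_{U^{N-1}}\le\delta$ and $|\limu\int r^\nu\overline{n^\nu}|\le\delta$.
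\item[{\bf 2.}] For admissible $f_i^\nu$, $i\ne j$, and any bounded interval $J$, there is a wave $n^\nu$ with $\limu\|D_j[f^\nu]-n^\nu\|_{L^2(J)}\le\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf 1.} Let $d$ be the infimum of $\limu\|f^\nu-n^\nu\|^2_{L^2(I)}$ over all waves. Choose $n^\nu$ attaining it within $\eta$. Projecting the values onto the unit disc, we may assume $|n^\nu|\le1$. Adding to $n^\nu$ multiples of any wave $\tilde n^\nu$, we get
\begin{equation}\label{eq:orth}
\Bigl|\limu\int r^\nu\overline{\tilde n^\nu}\Bigr|\le(\eta|I|)^{1/2}\sup|\tilde n^\nu|.
\end{equation}
This gives the second bound for small $\eta$. If the first bound failed, Lemma~\ref{lem:inv} applied to $r^\nu/2$ would give $A^\nu$ and $W^\nu\in{\cal K}$ for $\U$-almost all $\nu$. The $W^\nu$ converge uniformly along $\U$. The resulting wave contradicts (\ref{eq:orth}) if $\eta$ is small in terms of $\delta$.

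{\bf 2.} Enlarge $I$ so that it contains $J$ and the support of $D_j[f^\nu]$. Apply part 1 to $D^\nu=D_j[f^\nu]/C$, where $C$ makes this admissible. Then
$$
\int|r^\nu|^2=\int\overline{r^\nu}D^\nu-\int\overline{r^\nu}n^\nu .
$$
The first integral on the right is a value of $\Lambda$ with $\overline{r^\nu}$ in the $j$-th place. By Lemma~\ref{lem:vN} and part 1, both integrals are $O(\delta)$ in the limit.
\end{proof}

\begin{lemma}\label{lem:fact}
Let $g^\nu:\R^d\to G$ be polynomial for a fixed filtration, with $g^\nu(0)=1$. There are a connected rational subgroup $H$ and polynomial maps $\eps^\nu:\R^d\to G$ and $h^\nu:\R^d\to H$, equal to $1$ at the origin, such that $g^\nu=\eps^\nu h^\nu$, the limit $\eps=\limu\eps^\nu$ exists, and:
\begin{enumerate}
\item[{\bf 1.}] For every nonzero rational character $\chi$ of $H$, the norm of the polynomial $\chi\circ h^\nu$ tends to infinity along $\U$.
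\item[{\bf 2.}] For $\Psi\in C_c(\R^d\times G/\Gamma)$, with $d\eta$ the Haar probability measure of $H\Gamma/\Gamma$,
$$
\limu\int\Psi(z,g^\nu(z)\Gamma)\,dz=\iint\Psi(z,\eps(z)\eta)\,d\eta\,dz .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $H=G$ and $h^\nu=g^\nu$. Suppose that property 1 fails for some $\chi$. Let $i$ be the largest index such that $d\chi\ne0$ on $\h\cap\g_i$, and choose $B\in\h\cap\g_i$ with $d\chi(B)=1$. The degree of $\chi\circ h^\nu$ is at most $i$, so $\exp(\chi(h^\nu)B)$ is a polynomial map. It converges along $\U$. Split it off from $h^\nu$ on the left. The remaining factor takes values in the connected rational subgroup $\ker\chi$. Since the dimension drops, property 1 holds after finitely many steps.

Now apply (B) on $H/(H\cap\Gamma)$, with the filtration $\h\cap\g_i$, to $k\mapsto h(k/n)$, where $h:\R\to H$ is a fixed polynomial map. As $n\to\infty$, we have $\alpha_l\to0$ and $n^l\alpha_l\to(\chi\circ h)^{(l)}(0)$. Hence $\int_0^1W(h(y)\Gamma)dy$ is within $2\delta$ of $\int Wd\eta$, unless all nonconstant coefficients of $\chi\circ h$ are bounded by $C$ for one of finitely many $\chi$.

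For each nonzero integer character $\chi$ of $H$, the polynomials $\chi\circ h^\nu$ divided by their norms converge along $\U$ to a nonconstant polynomial. Choose $\omega\in\R^d$ at which none of the leading homogeneous parts of these countably many limits vanishes. For fixed $\ell>0$, a nonconstant coefficient of $y\mapsto\chi(h^\nu(z+y\ell\omega))$ then tends to infinity, locally uniformly in $z$. Therefore
$$
\limu\int_0^1W\bigl(h^\nu(z+y\ell\omega)\Gamma\bigr)dy=\int Wd\eta
$$
locally uniformly in $z$. Multiply by $b\in C_c(\R^d)$, integrate in $z$, and let $\ell\to0$. This gives $\limu\int b\,W(h^\nu\Gamma)=\int b\int Wd\eta$. Property 2 follows by the Stone--Weierstrass theorem, since $\eps^\nu\to\eps$ locally uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first construct the phases.

\begin{claim}\label{cl:1}
Any phase system of step $\le N-2$, possibly empty, can be enlarged along a subsequence to one of step $\le N-2$ that is closed for the data.
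\end{claim}
We add phases in stages. Suppose that at stage $n$ we have a system with space $Y_n$. Choose a countable family ${\cal W}_n\subset C_c(\R\times Y_n\times[-M,M])$ that contains ${\cal W}_{n-1}$ and, for each integer $R$, is dense among the functions supported in $|y|\le R$. For each $j$, each tuple $(W_i)_{i\ne j}$ from ${\cal W}_n$, and each $k\ge1$, Lemma~\ref{lem:comp} gives a wave. Multiplied by a continuous cutoff in $y$, it approximates $D_j[(W_i(z_i^\nu))]$ within $1/k$ in $L^2(\R)$ along $\U$. Adjoin the phases of these countably many waves, and pass to stage $n+1$.

Take the union of all stages. Every $W\in C_c(Z)$ is a uniform limit of functions from $\bigcup_n{\cal W}_n$ with a common compact support, and $D_j$ is continuous under such limits. Only countably many numerical $\U$-limits are involved: the approximation errors, and the integrals of countable dense families of test functions for ${\bf P}$ and $\rho_j$. Along a suitable subsequence they are all ordinary limits. This proves the claim, and with it the first assertion of the theorem.

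\smallskip
Now let the system be closed for the data.

{\bf 1.} Apply Lemma~\ref{lem:fact} to the polynomial maps of $(x,t)$ whose components are the relevant $\exp((x-\la_jt)A^\nu)$.

{\bf 2.} Fix $j$ and $W_i\in C_c(Z)$, $i\ne j$. Let $D(y,\theta)$ be the profile of their transversal integral. For $W\in C_c(Z)$ we have
$$
\int W(z_j)\prod_{i\ne j}W_i(z_i)\,d{\bf P}=\lim_\nu\int W(z_j^\nu)D_j[(W_i(z_i^\nu))]\,dy=\int WD\,d\rho_j .
$$
The equality of the outer terms extends to bounded Borel $W$ with compact support. Since $D$ does not depend on $a$, the left-hand side is unchanged when $W$ is replaced by $\int W\,d\sigma_j$. This invariance extends to bounded Borel $W_i$ with compact support, because the image of ${\bf P}$ under $(z_i,t)$ is $\rho_i\otimes dt$. Performing the replacement for $j=1,\dots,N$ in turn, we obtain the product formula. In particular, the inner integral in (\ref{eq:prof}) equals $E_j[F_j(x,\tau,U_1,\dots,U_N)]$.

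{\bf 3.} For a bounded continuous function $\Psi(x,t,z_1,\dots,z_N)$, put
$$
\Psi^\nu(x,t)=\Psi\bigl(x,t,z_1^\nu(y_1),\dots,z_N^\nu(y_N)\bigr).
$$
\begin{claim}\label{cl:2}
The sequence $\int_0^t\Psi^\nu(y+\la_j\tau,\tau)\,d\tau$ has the profile $\int_0^t(E_j\Psi)(z,\tau)\,d\tau$.
\end{claim}
First let $\Psi=\prod_iW_i(z_i)$ with $W_i\in C_c(Z)$, and integrate over all $\tau\in\R$. The integral equals $W_j(z_j^\nu)D_j[(W_i(z_i^\nu))]$, so it has a profile $J$. Testing against $W(z_j^\nu)$ gives $\int JW\,d\rho_j=\int\Psi W(z_j)\,d{\bf P}$. Thus $J=\int_\R E_j\Psi\,d\tau$.

The variables $x,t$ are linear functions of $y_1,y_2$. By the Stone--Weierstrass theorem, the same conclusion therefore holds for every continuous $\Psi$ with compact support. Approximating $1_{[0,t]}(\tau)$ by continuous functions and cutting off large $|y|$, we obtain the claim for each fixed $t$. Both sides are Lipschitz in $t$, uniformly in $\nu$. Piecewise linear interpolation in $t$ finishes the proof of the claim.

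\smallskip
Let $S^\nu$ and $S$ be the operators on the right of (\ref{eq:int}) and (\ref{eq:prof}). Let $L$ be a Lipschitz constant of $F$ for the maximum norm. All these operators contract the norm ${\rm ess\,sup}\,e^{-2Lt}\max_j|\cdot|$ by the factor $1/2$. Hence (\ref{eq:prof}) has a unique bounded solution. Moreover, the Picard iterates starting from $\vphi_j^\nu(y)$ and from $a$ converge uniformly, at a rate independent of $\nu$. It suffices to show that if each $w_i^\nu$ has a profile $U_i$, then $(S^\nu w^\nu)_j$ has the profile $(SU)_j$.

The weights $e^{-|y_i|}$ are comparable for $0\le t\le T$. So $S^\nu$ and $S$ are Lipschitz for $\|\cdot\|$, uniformly in $\nu$. We may therefore assume that $w_i^\nu=V_i(z_i^\nu,t)$ and $U_i=V_i$, with $V_i$ bounded and continuous. Since $F$ is uniformly Lipschitz in $u$, its mollifications in $(x,t)$ converge to it in the weighted $L^2$ norm of the supremum over any bounded set of $u$. So we may also assume that $F$ is continuous. The assertion is then Claim~\ref{cl:2} with $\Psi=F_j(x,t,V_1(z_1,t),\dots,V_N(z_N,t))$.

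Finally, (\ref{eq:young}) follows from part 2 after approximating each $w_j^\nu$ by $V_j(z_j^\nu,t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The first assertion is Claim~\ref{cl:1} for zero data. For the second, let $\T=\R/\Z$. Choose Borel functions $K_j(y,\theta,\xi)$ that map Lebesgue measure in $\xi\in\T$ to $\sigma_j(y,\theta;\cdot)$. Choose continuous $K_j^n$ with values in $[-M,M]$ that converge to $K_j$ almost everywhere for $dy\,\mu_y(d\theta)\,d\xi$. Put
$$
\vphi_j^\nu(y)=K_j^{n}\bigl(y,\theta^\nu(y),\ell y^{N-1}\bigr),\qquad n=n(\nu),\quad\ell=\ell(\nu).
$$
For $W$ in a countable dense subset of $C_c(Z)$, write $W(z_j^\nu)=b^\nu+r^\nu$, where
$$
b^\nu(y)=\int_\T W\bigl(y,\theta^\nu(y),K_j^n(y,\theta^\nu(y),\xi)\bigr)d\xi .
$$
If $n(\nu)\to\infty$ slowly enough, then each $b^\nu$ has the profile $\int Wd\sigma_j$.

For fixed $\nu$ and $n$, the function $r^\nu$ is approximated, uniformly in $y$ and $\ell$, by finite sums of terms $c(y)e(k\ell y^{N-1})$ with $k\ne0$. The integral defining the $U^{N-1}$ norm of such a term has the phase $\pm k\ell(N-1)!\,h_1\cdots h_{N-1}$. By the Riemann--Lebesgue lemma it tends to $0$ as $\ell\to\infty$, and so does the integral of the term itself. Using the triangle inequality for the Gowers norm, we can choose $\ell(\nu)$ so that $\int r^\nu\to0$ and $\|r^\nu\|_{U^{N-1}}\to0$ for all our $W$.

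The first limit identifies the two-scale Young measure as $\sigma_j$. By the second and Lemma~\ref{lem:vN}, replacing $W_i(z_i^\nu)$ by $b_i^\nu$ changes a transversal integral by $o(1)$ in $L^2$. The transversal integrals of the $b_i^\nu$ have profiles independent of $a$, because the system is closed and $D_j$ is $L^2$-continuous on admissible functions. A further extraction gives the limit ${\bf P}$.
\end{proof}

\section{Examples}

\subsection{Three equations}
For $N=3$ all factors of $Y$ are tori and all phases are linear. The measures $m_{x,t}$ are Haar measures on translates of closed subgroups. This is the setting of \cite{MS}.

\subsection{The step cannot be lowered}
Let $d=N-2$ and $c_i=\prod_{k\ne i}(\la_i-\la_k)^{-1}$. Up to a factor, $\sum_ic_iy_i^d=0$ is the only linear relation among the $y_i^d$. Put $f_i^\nu(y)=\cos(2\pi\nu c_iy^d)$. Expanding the cosines, we find $\prod_if_i^\nu(y_i)\rightharpoonup2^{1-N}$.

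Take $\vphi_1^\nu=0$ and $F_1=u_2\cdots u_N$, truncated for large $u$. For $i\ge2$ take $\vphi_i^\nu=f_i^\nu$ and $F_i=0$. Then $w_1^\nu f_1^\nu\rightharpoonup2^{1-N}t$.

Now let $\exp(yA^\nu)\Gamma$ be any phase of step $<d$. Apply Lemma~\ref{lem:fact} to $(\exp(yA^\nu),\nu c_1y^d)$ in $G\times\R$, placing the factor $\R$ in all levels $\le d$ of the filtration. Level $d$ consists of this factor alone, and the coefficient of $y^d$ in $\log h^\nu$ is nonzero for $\U$-almost all $\nu$. Hence $H\supset\{1\}\times\R$. It follows that $f_1^\nu$ is asymptotically orthogonal to every continuous function of $y$ and of this phase. So $w_1^\nu$ has no profile for any phase system of step $<N-2$, along any subsequence.

\subsection{Classical boundary conditions}
Consider (\ref{eq:1}), (\ref{eq:2}) for $0<x<1$, with nonzero speeds. Prescribe $u_j^\nu=h_j(t)$ at $x=0$ if $\la_j>0$, and at $x=1$ if $\la_j<0$. Let the $h_j$ be bounded, continuous, and independent of $\nu$. For linear systems with smooth coefficients and boundary data, solutions eventually become smooth \cite{K}. In the nonlinear problem, the part of the oscillations that is not a function of the phases disappears in finite time.

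\begin{corollary}
Let $T>T_0=\max_j|\la_j|^{-1}$. There are a subsequence and a phase system of step $\le N-2$ with the following property. For every $j$ and $\delta>0$, some continuous $V$ satisfies
$$
\limsup_\nu\bigl\|u_j^\nu-V(x,t,\theta^\nu(x-\la_jt))\bigr\|_{L^2((0,1)\times(T_0,T))}\le\delta .
$$
\end{corollary}
\begin{proof}
Extend $F$ by zero for $x\notin(0,1)$. On the inflow side, extend $\vphi_j^\nu$ by transporting $h_j$ back along the characteristics. On the other side, extend it by zero. This gives a problem of the form (\ref{eq:1}), (\ref{eq:2}) with the same solution in the strip. For $t>T_0$ and $0<x<1$, the point $y_j$ lies on the inflow side, where $\vphi_j^\nu$ is a fixed continuous function. Now apply part 3 of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Heisenberg waves}\label{sec:heis}
Let $G=\R^3$ with the product $(a,b,c)(a',b',c')=(a+a',b+b',c+c'+ab')$, and let $\Gamma=\Z^3$. Choose a continuous $\psi$ supported in $(-1/2,1/2)$ with $\psi(0)=1$. The function $W(a,b,c)=\sum_k\psi(b+k)e(c+ka)$ is right $\Gamma$-invariant and equals $1$ at the identity. Along the orbit $(\nu\alpha y,\nu\beta y,\nu^2\alpha\beta y^2/2)$ it gives
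$$
\Theta^\nu_{\alpha,\beta}(y)=\sum_{k\in\Z}\psi(\nu\beta y+k)\,e\bigl(\tfrac12\nu^2\alpha\beta y^2+k\nu\alpha y\bigr).
$$
If $\alpha,\beta$ are linearly independent over $\Q$, this sequence is asymptotically orthogonal to all polynomial phases (Lemma~\ref{lem:symb} below). Nevertheless, we shall see that such waves can resonate.

\section{Polynomial phases}

A resonance in geometric optics is an identity $\sum_j\psi_j(y_j)=0$. Applying $\prod_{i\ne j}(\partial_t+\la_i\partial_x)$ to it shows that each $\psi_j$ is a polynomial of degree $\le N-2$. It is thus natural to ask whether scalar polynomial phases are enough. A {\it polynomial phase system} is a countable family of sequences of real polynomials, each sequence having bounded degree, taken modulo $1$. Its space $Y$ is a product of circles. For $N=4$ let
$$
\kappa=\frac{(\la_1-\la_2)(\la_3-\la_4)}{(\la_1-\la_3)(\la_2-\la_4)}.
$$

We attach an algebraic invariant to waves of step two. Let ${\cal P}$ be the real vector space of sequences of polynomials on $\R^d$ that have bounded degree and vanish at $0$, modulo those whose coefficients have finite $\U$-limits.

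A {\it pure wave} on $\R^d$ is a sequence $W(g^\nu(z)\Gamma)$ of the following kind. The group $G$ has step $\le2$. The maps $g^\nu$ are polynomial for a fixed filtration, with $g^\nu(0)=1$. The function $W$ is continuous, and
$$
W(c\eta)=e(\xi(c))W(\eta)\qquad\mbox{for }c\in[G,G],
$$
where $\xi$ is an integer character of $[G,G]$. Fej\'er summation on the torus $[G,G]/(\Gamma\cap[G,G])$ shows that every continuous function on $G/\Gamma$ is a uniform limit of finite sums of such $W$.

The alternating form $\xi([g,g'])$ can be written as $\sum_k\chi_k\wedge\chi_k'$ with rational characters $\chi_k,\chi'_k$ of $G$. The {\it symbol} of the pure wave, in the given representation, is
$$
\Omega=\sum_k[\chi_k\circ g^\nu]\wedge[\chi_k'\circ g^\nu]\in{\textstyle\bigwedge^2_\Q}{\cal P}.
$$
Symbols add under multiplication and change sign under conjugation. A polynomial exponential $e(P^\nu)$ with $P^\nu(0)=0$ has symbol zero.

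\begin{lemma}\label{lem:symb}
Let $f^\nu$ be a pure wave with symbol $\Omega$.
\begin{enumerate}
\item[{\bf 1.}] If $\Omega\ne0$, then $\limu\int bf^\nu e(P^\nu)=0$ for all $b\in L^1$ and all real polynomials $P^\nu$ of bounded degree.
\item[{\bf 2.}] Let $\Omega=0$, and let the filtration be the lower central series. Then, on any compact set and along $\U$, the sequence $f^\nu$ is uniformly approximable by finite sums $\sum_kb_k(z)e(P_k^\nu(z))$ with continuous $b_k$, $\deg P_k^\nu\le2$, and $P_k^\nu(0)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Factor $g^\nu=\eps^\nu h^\nu$ by Lemma~\ref{lem:fact}. For a rational character $\chi$ of $G$ we have $[\chi\circ g^\nu]=[\chi\circ h^\nu]$. The map $\chi\mapsto[\chi\circ h^\nu]$ is injective on the rational characters of $H$, and hence so is its exterior square. Therefore $\Omega=0$ if and only if $\xi$ vanishes on $[H,H]$.

{\bf 1.} Multiplication by $e(P^\nu-P^\nu(0))$ does not change the symbol, so we may assume $P^\nu=0$. Choose $c\in[H,H]$ with $e(\xi(c))\ne1$. This element is central in $G$ and preserves $d\eta$. Hence $\int W(\eps(z)\eta)\,d\eta=0$, and Lemma~\ref{lem:fact} gives the assertion.

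{\bf 2.} The function $(z,\eta)\mapsto W(\eps(z)\eta)$ on $\R^d\times H\Gamma/\Gamma$ is invariant under $[H,H]$. So it is a continuous function of $z$ and of a point of the torus $H/[H,H](H\cap\Gamma)$. Approximate it by trigonometric polynomials on this torus and substitute $\eta=h^\nu(z)\Gamma$. The resulting phases $\chi\circ h^\nu$ have degree $\le2$.
\end{proof}

Let ${\cal V}$ be the real vector space of numerical sequences modulo those with finite $\U$-limit. A pure wave $f_i^\nu$ built on a phase $\exp(yA_i^\nu)\Gamma$ has its symbol $\Omega_i$ in $\bigwedge^2_\Q{\cal V}$. We view $\Omega_i$ as an antisymmetric element of ${\cal V}\otimes_\Q{\cal V}$, which is a module over the commutative ring ${\cal R}=\R\otimes_\Q\R$. Put $p_i=\la_i\otimes1$ and $q_i=1\otimes\la_i$.

The substitution $y=x-\la_it$ sends $\alpha y$ to $\alpha x-\la_i\alpha t$. Separating the $x$ and $t$ components in both tensor factors, we see that the pure wave $\prod_if_i^\nu(y_i)$ on $\R^2$ has symbol zero if and only if
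\begin{equation}\label{eq:alg}
\sum_i\Omega_i=\sum_ip_i\Omega_i=\sum_iq_i\Omega_i=\sum_ip_iq_i\Omega_i=0 .
\end{equation}

\begin{lemma}\label{lem:alg}
If $N=4$ and $\kappa$ is transcendental, then (\ref{eq:alg}) has only the zero solution in ${\cal V}\otimes_\Q{\cal V}$. If $N=4$ and $\kappa$ is algebraic, or if $N\ge5$, then it has a nonzero solution with antisymmetric $\Omega_i\in{\cal R}$.
\end{lemma}
\begin{proof}
For $N=4$, a Laplace expansion shows that the determinant of (\ref{eq:alg}) is
$$
(p_1-p_2)(p_3-p_4)(q_1-q_3)(q_2-q_4)-(p_1-p_3)(p_2-p_4)(q_1-q_2)(q_3-q_4).
$$
This is a unit of ${\cal R}$ times $\kappa\otimes1-1\otimes\kappa$.

Let $\tau$ be transcendental and let $E$ be a real vector space. Then $E\otimes_\Q E$ is a free module over $\Q(\tau)\otimes_\Q\Q(\tau)$. This ring is a localization of $\Q[X,Y]$, hence an integral domain. So $\tau\otimes1-1\otimes\tau$ acts injectively on $E\otimes_\Q E$. The first assertion follows by Cramer's rule.

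If $\kappa$ has minimal polynomial $P$, write $P(X)-P(Y)=(X-Y)Q(X,Y)$. The element $Q(\kappa\otimes1,1\otimes\kappa)$ annihilates the determinant. It is nonzero, since multiplication ${\cal R}\to\R$ maps it to $P'(\kappa)\ne0$.

By McCoy's theorem \cite{Mc}, a homogeneous linear system over a nonzero commutative ring has a nonzero solution if it has more unknowns than equations, or if it is square and its determinant has a nonzero annihilator. So in both remaining cases (\ref{eq:alg}) has a nonzero solution $\Omega\in{\cal R}^N$. Exchanging the tensor factors gives another solution $\Omega^*$. If $\Omega\ne\Omega^*$, take $\Omega-\Omega^*$. Otherwise take $(\tau\otimes1-1\otimes\tau)\Omega$ with $\tau$ transcendental.
\end{proof}

\begin{theorem}\label{thm:poly}
\begin{itemize}
\item {\rm Sufficiency.} Let $N=3$, or let $N=4$ and $\kappa$ be transcendental. Then Theorem~\ref{thm:main} holds with a polynomial phase system of degree $\le N-2$.
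\item {\rm Necessity.} In all other cases there are a smooth $F$ and two bounded sequences of data $\vphi^\nu,\tilde\vphi^\nu$ with the following properties. For every polynomial phase system and every $\Psi\in C_c(\R\times Y\times\R^N)$,
\begin{equation}\label{eq:same}
\int\bigl[\Psi(y,\theta^\nu(y),\vphi^\nu(y))-\Psi(y,\theta^\nu(y),\tilde\vphi^\nu(y))\bigr]dy\to0 ,
\end{equation}
but the corresponding solutions converge weakly to different limits.
\end{itemize}
\end{theorem}

\begin{proof}
{\it Sufficiency.} For $N=3$ the phases of Theorem~\ref{thm:main} are linear. Let $N=4$. We show that each transversal integral $D^\nu=D_j[f^\nu]$ is approximable in $L^2(I)$, along $\U$, by finite sums $\sum_k b_k(y)e(P_k^\nu(y))$ with $\deg P_k^\nu\le2$. The proof of Theorem~\ref{thm:main} then goes through with this fact in place of part 2 of Lemma~\ref{lem:comp}.

Let $f_j^\nu$ be $1_I$ times a pure wave built on a phase, with symbol $\Omega_j\ne0$. We claim that $\limu\Lambda(f^\nu)=0$ for all admissible $f_i^\nu$, $i\ne j$. By part 1 of Lemma~\ref{lem:comp} and Lemma~\ref{lem:vN}, we can replace these $f_i^\nu$ by $1_I$ times waves, with an arbitrarily small error. By uniform approximation and multilinearity we can take these waves to be pure. As $\Omega_j\ne0$, Lemma~\ref{lem:alg} shows that (\ref{eq:alg}) fails. So the product has nonzero symbol, and the claim follows from Lemma~\ref{lem:symb}.

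By Lemma~\ref{lem:comp}, $D^\nu$ is within $\delta$ of a sum $n_0^\nu+n_1^\nu$. Here $n_0^\nu$ is a finite sum of pure waves with zero symbol, and $n_1^\nu$ is a finite sum of pure waves with nonzero symbols. In the limit, $n_1^\nu$ is orthogonal on $I$ to $D^\nu$ by the claim, and to $n_0^\nu$ by part 1 of Lemma~\ref{lem:symb}. Hence $D^\nu$ is within $\delta$ of $n_0^\nu$. Part 2 of Lemma~\ref{lem:symb} gives the required approximation.

\smallskip
{\it Necessity.} Take the solution from Lemma~\ref{lem:alg} and write $\Omega_i=\sum_k\alpha_{ik}\wedge\beta_{ik}$. Fix $j$ with $\Omega_j\ne0$. Put
$$
f_i^\nu=\prod_k\Theta^\nu_{\alpha_{ik},\beta_{ik}},
$$
with the waves of Section~\ref{sec:heis}. For every free ultrafilter, the map $\alpha\mapsto[(\nu\alpha)_\nu]$ is an $\R$-linear embedding of $\R$ into ${\cal V}$. The symbol of $f_i^\nu$ is the image of $\Omega_i$ under this embedding. So $f_j^\nu$ has nonzero symbol, while $\prod_if_i^\nu(y_i)$ has symbol zero.

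Choose $r>0$ so that the intervals $I_i=\{|y+\la_iT/2|<r\}$ are disjoint. Let $B$ be a disc about the origin on which $|t|<T/4$ and all $|y_i|<r$. By Lemma~\ref{lem:fact},
$$
\limu\iint_B\prod_i|f_i^\nu(y_i)|^2dx\,dt>0,
$$
because $\eps(0)=1$ and the function defining the product equals $1$ at the identity coset. By part 2 of Lemma~\ref{lem:symb}, there are $b\in C_c^\infty(B)$ and polynomials $P^\nu(x,t)$ of degree $\le2$ such that
$$
\limu\iint b\,e(-P^\nu)\prod_if_i^\nu(y_i)\,dx\,dt\ne0 .
$$
Since $y_1^2,y_2^2,y_3^2$ span the quadratic forms, we can write $P^\nu=\sum_{i\le3}P_i^\nu(y_i)$. Absorb $e(-P_i^\nu)$ into $f_i^\nu$, which does not change the symbols. Expand all factors into real and imaginary parts. We obtain a real $b$ and choices $g_i^\nu\in\{{\rm Re}f_i^\nu,{\rm Im}f_i^\nu\}$ such that, along a subsequence,
$$
\iint b\prod_ig_i^\nu(y_i)\,dx\,dt\to c\ne0 .
$$
Define $\vphi_i^\nu(y)=1_{I_i}(y)\,g_i^\nu(y+\la_iT/2)$. Let $\tilde\vphi^\nu$ be obtained from $\vphi^\nu$ by changing the sign of the $j$-th component.

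The two data agree outside $I_j$, and on $I_j$ only their $j$-th components can be nonzero. An odd power of $g_j^\nu$ is a linear combination of pure waves $(f_j^\nu)^k(\overline{f_j^\nu})^l$ with $k\ne l$. Their symbols $(k-l)\Omega_j$ are nonzero. By part 1 of Lemma~\ref{lem:symb}, valid for every free ultrafilter, these waves are asymptotically orthogonal to all polynomial exponentials. This proves (\ref{eq:same}) when $\Psi$ is a product of a function of $y$, a character of $Y$, and a polynomial in the last variable. The general case follows by density.

Finally, let $F_i=0$ for $i\ge2$ and $F_1=\delta\,b(x,t-T/2)\,u_1\cdots u_N$, smoothly truncated for large $u$. The first equation is linear in $u_1$. For $3T/4<t<T$ it gives
$$
\int u_1^\nu(x,t)\,dx=\int\vphi_1^\nu\,dy+\delta\iint b\prod_ig_i^\nu(y_i)\,dx\,dt+O(\delta^2),
$$
uniformly in $\nu$. For the data $\tilde\vphi^\nu$ the middle term changes sign, while $\int(\vphi_1^\nu-\tilde\vphi_1^\nu)\,dy\to0$ by (\ref{eq:same}). Pass to a subsequence along which both sequences of solutions converge weakly. The integrals in $x$ of the first components of the limits differ by $2\delta c+O(\delta^2)$, which is nonzero for small $\delta>0$.
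\end{proof}

\begin{thebibliography}{99}
\bibitem{C} M. Christ, On implicitly oscillatory quadrilinear integrals, arXiv:2204.03780.
\bibitem{FW} H. Furstenberg, B. Weiss, A mean ergodic theorem for $\frac1N\sum_{n=1}^Nf(T^nx)g(T^{n^2}x)$, in: Convergence in Ergodic Theory and Probability, de Gruyter, 1996, 193--227.
\bibitem{Go} W. T. Gowers, A new proof of Szemer\'edi's theorem, Geom. Funct. Anal. 11 (2001), 465--588.
\bibitem{GT} B. Green, T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, Ann. of Math. 175 (2012), 465--540.
\bibitem{GTZ} B. Green, T. Tao, T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, Ann. of Math. 176 (2012), 1231--1372.
\bibitem{HK} B. Host, B. Kra, Nonconventional ergodic averages and nilmanifolds, Ann. of Math. 161 (2005), 397--488.
\bibitem{HMR} J. Hunter, A. Majda, R. Rosales, Resonantly interacting, weakly nonlinear hyperbolic waves II, Stud. Appl. Math. 75 (1986), 187--226.
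\bibitem{JMR93} J.-L. Joly, G. M\'etivier, J. Rauch, Resonant one dimensional nonlinear geometric optics, J. Funct. Anal. 114 (1993), 106--231.
\bibitem{JMR95} J.-L. Joly, G. M\'etivier, J. Rauch, Trilinear compensated compactness and nonlinear geometric optics, Ann. of Math. 142 (1995), 121--169.
\bibitem{K} I. Kmit, Smoothing solutions to initial-boundary problems for first-order hyperbolic systems, arXiv:0908.2189.
\bibitem{LR} M. Laczkovich, I. Z. Ruzsa, The number of homothetic subsets, in: The Mathematics of Paul Erd\H{o}s II, Springer, 1997, 294--302.
\bibitem{Mc} N. H. McCoy, Rings and Ideals, Carus Math. Monographs 8, 1948.
\bibitem{MPT} D. McLaughlin, G. Papanicolaou, L. Tartar, Weak limits of semilinear hyperbolic systems with oscillating data, Lecture Notes in Physics 230, Springer, 1985, 277--289.
\bibitem{MS} G. M\'etivier, S. Schochet, Trilinear resonant interactions of semilinear hyperbolic waves, Duke Math. J. 95 (1998), 241--304.
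\bibitem{T} L. Tartar, Solutions oscillantes des \'equations de Carleman, S\'eminaire Goulaouic--Meyer--Schwartz 1980--1981, \'Ecole Polytechnique.
\bibitem{Zi} T. Ziegler, Universal characteristic factors and Furstenberg averages, J. Amer. Math. Soc. 20 (2007), 53--97.
\end{thebibliography}

\end{document}
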